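\documentclass{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{remark}
\newtheorem{example}[equation]{Example}
\newtheorem{non-example}[equation]{Non-Example}

\newcommand{\cC}{{\mathcal C}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\fX}{{\mathfrak X}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\Db}{\mathrm{D}^{\mathrm b}}
\newcommand{\Knum}{K_{\mathrm{num}}}
\newcommand{\ctr}{\mathbin{\lrcorner}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
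\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\At}{At}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Sp}{Sp}

\begin{document}

\title{Spherical objects on hyper-K\"ahler and Calabi--Yau varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Beckmann's conjecture that a projective hyper-K\"ahler manifold of dimension greater than two carries no spherical objects. More generally, on a projective holomorphic symplectic variety every non-zero complex $E$ with $\Ext^{-1}(E,E)=0$ has $\Ext^2(E,E)\neq0$. We also show that, on certain Calabi--Yau threefolds, spherical twists realize every isometry of the numerical Grothendieck group. This gives a negative answer to the question of Lieblich and Olsson whether a strongly filtered derived equivalence implies birationality.
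\end{abstract}

\maketitle

\section{Introduction}
Let $X$ be a connected smooth projective complex variety of dimension $d$ with trivial canonical bundle. An object $E$ of its bounded derived category $\Db(X)$ is {\em spherical} if $\Ext^*(E,E)\simeq\bbC\oplus\bbC[-d]$. Seidel and Thomas \cite{ST} introduced these objects as mirror counterparts of Lagrangian spheres, and attached to each of them an autoequivalence, the spherical twist. On a K3 surface or a strict Calabi--Yau variety every line bundle is spherical, and the twists are the basic source of symmetries of $\Db(X)$ which are not visible on $X$.

On a hyper-K\"ahler manifold of dimension $2n>2$, line bundles are no longer spherical. Huybrechts and Thomas \cite{HT} found a substitute, the $\bbP^n$-objects, whose self-extensions form the cohomology ring of $\bbP^n$. A spherical object would have to be a rather unusual complex. Beckmann \cite[Appendix~A]{Beckmann} showed that its Mukai vector is annihilated by the Looijenga--Lunts--Verbitsky (LLV) algebra. He excluded spherical objects when the cohomology is generated in degrees less than $2n-1$, which covers the types $\mathrm{K3}^{[n]}$ and OG10, and conjectured that the following question always has a negative answer.

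\medbreak
\noindent\textbf{Question:}\textit{ Can a projective hyper-K\"ahler manifold of dimension greater than two carry a spherical object?}
\medbreak

The difficulty is that classes annihilated by the LLV algebra do exist. On a generalized Kummer fourfold they span a space of dimension $80$; see \cite{GKLR}. We prove the conjecture in all cases, as a consequence of the theorem below. We call $X$ {\em symplectic} if $d>0$ and $X$ has a nowhere degenerate holomorphic $2$-form. It need not be irreducible symplectic or simply connected.

\begin{theorem}\label{thm:main}
Let $X$ be a symplectic variety and $E\in\Db(X)$ an object with $\Ext^2(E,E)=0$.
\begin{itemize}
\item[(i)] The class of $E$ in $K_0(X)$ is an integral combination of classes of skyscraper sheaves. In particular $\chi(E,E)=0$.
\item[(ii)] If moreover $\Ext^{-1}(E,E)=0$, then $E=0$.
\end{itemize}
\end{theorem}

The idea is that $E$ is unobstructed, so it follows $X$ along a formal deformation which is both non-algebraic and twisted by a gerbe. The cohomology sheaves of the deformed complex, taken modulo torsion, then deform one by one. This replaces a condition on the Mukai vector of $E$, which is an alternating sum, by conditions on the Chern characters of sheaves, whose leading terms are effective cycles. Only sheaves of finite length satisfy them.

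The study of $\Db(X)$ through formal non-algebraic and twisted deformations is due, for K3 surfaces, to Huybrechts, Macr\`i and Stellari \cite{HMS1,HMS2}. The scarcity of subvarieties on a very general hyper-K\"ahler manifold goes back to Verbitsky \cite{Verbitsky}.

Section~\ref{sec:spherical} lists the consequences of Theorem~\ref{thm:main}. Section~\ref{sec:filtered} concerns the opposite behaviour of Calabi--Yau threefolds, where an abundance of spherical objects settles a question of Lieblich and Olsson. The proofs occupy \S\S\ref{sec:twisted}--\ref{sec:proofs}.

\section{Spherical objects}\label{sec:spherical}
The first consequence of Theorem~\ref{thm:main} contains Beckmann's conjecture.

\begin{theorem}\label{thm:spherical}
A symplectic variety of dimension greater than two has no spherical objects. In particular, this holds for projective hyper-K\"ahler manifolds of dimension greater than two, of any deformation type.
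\end{theorem}

For a complex of non-zero rank, the trace map shows that $\Ext^2(E,E)$ contains $H^2(X,\cO_X)$. The second consequence gives non-vanishing with no assumption on the Chern character.

\begin{theorem}\label{thm:heart}
Let $X$ be a symplectic variety and $E$ a non-zero object in the heart of a $t$-structure on $\Db(X)$, for instance a coherent sheaf or a Bridgeland semistable object. Then $\Ext^2(E,E)\neq0$.
\end{theorem}

\begin{example}
A line bundle on a hyper-K\"ahler manifold has one-dimensional $\Ext^2$. So the lower bound in Theorem~\ref{thm:heart} is attained.
\end{example}

The hypothesis on negative extensions cannot be removed from Theorem~\ref{thm:main}(ii).

\begin{non-example}
Let $X$ be hyper-K\"ahler of dimension $2n\geq4$, so that $H^*(X,\cO_X)=\bbC[h]/(h^{n+1})$ with $h$ of degree $2$. Let $E$ be the cone of $h:\cO_X[-2]\to\cO_X$, a construction from \cite{HT}. Then $H^i(X,E)$ is one-dimensional for $i=0,2n+1$ and zero otherwise. Hence $\Ext^i(E,E)$ is one-dimensional for $i=-1,0,2n,2n+1$ and zero otherwise. Thus $E\neq0$ and $\Ext^2(E,E)=0$. The class of $E$ in $K_0(X)$ is zero, in agreement with Theorem~\ref{thm:main}(i).
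\end{non-example}

\section{Filtered equivalences}\label{sec:filtered}
An equivalence $\Db(X)\simeq\Db(Y)$ acts on Chow groups and on cohomology, but in general it mixes the degrees. Following Lieblich and Olsson \cite{LO} (see also \cite[\S2.1.4]{CL}), it is called {\em strongly filtered} if it preserves the codimension filtration on the numerical Chow ring and the Hochschild--Kostant--Rosenberg (HKR) filtrations on Hochschild homology and cohomology. They asked whether the existence of such an equivalence forces $X$ and $Y$ to be birational. The answer is positive for K3 surfaces \cite{LO1} and for threefolds of positive irregularity \cite{LO}.

Consider $\Gr=\Gr(2,5)\subset\bbP^9$. For a general $g\in\mathrm{PGL}_{10}(\bbC)$, put
\begin{equation}\label{eq:XY}
X=\Gr\cap\, g\Gr,\qquad Y=\Gr^\vee\cap\,(g\Gr)^\vee,
\end{equation}
where $(-)^\vee$ denotes the projective dual. Then $Y$ is also an intersection of two general translates of $\Gr$. Both varieties are smooth threefolds of degree $25$ with trivial canonical bundle, $h^{1,0}=h^{2,0}=0$ and $b_2=1$. They are derived equivalent by Kuznetsov--Perry \cite{KP}. They are not birational, by Ottem--Rennemo \cite{OR} and Borisov--C\u{a}ld\u{a}raru--Perry \cite{BCP}.

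Write $\Knum(X)$ for the quotient of $K_0(X)$ by the kernel of the Euler form. It is a lattice of rank four with an alternating form.

\begin{theorem}\label{thm:sp}
For $X$ as in \eqref{eq:XY}, the Euler form on $\Knum(X)$ is unimodular, and spherical twists generate its full isometry group $\Sp_4(\bbZ)$.
\end{theorem}

Groups generated by symplectic transvections were studied in general by Janssen \cite{Janssen}; here a direct computation suffices. Theorem~\ref{thm:sp} allows us to prescribe the action of an equivalence on even cohomology.

\begin{theorem}\label{thm:LO}
For the non-birational threefolds \eqref{eq:XY}, there is an equivalence $\Phi:\Db(X)\to\Db(Y)$ whose action $H^*(X,\bbQ)\to H^*(Y,\bbQ)$ is an isomorphism of graded rings preserving Hodge structures and hyperplane classes. This equivalence is strongly filtered. Hence the question of Lieblich and Olsson has a negative answer.
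\end{theorem}

\section{Twisted deformations}\label{sec:twisted}
This section sets up a form of the obstruction theory of complexes suited to our purpose; compare \cite{Lowen,Toda}. Let $X$ be as in the introduction, and fix a finite affine open cover $U_1,\ldots,U_m$. For $I=(i_0<\cdots<i_p)$ we put $U_I=U_{i_0}\cap\cdots\cap U_{i_p}$. For a module $M$ and a scalar $t$, we write $M/t$ and $M[t]$ for the cokernel and kernel of $t$.

\subsection{Twisted sheaves}
Let $\fX$ be a flat formal deformation of $X$ over $\bbC[[t]]$, not necessarily algebraizable. It has the same underlying space as $X$. The rings $R_I=\cO_\fX(U_I)$ are noetherian and $t$-adically complete. Since $U_i$ is smooth and affine, we can choose isomorphisms $R_i\simeq\cO_X(U_i)[[t]]$ of deformations. Let $s_i$ be the resulting ring sections of $\cO_\fX/t^2\to\cO_X$ over $U_i$. Then $s_j-s_i=t\kappa_{ij}$ for a cocycle of vector fields $\kappa_{ij}$. Its class $\kappa\in H^1(X,T_X)$ is the Kodaira--Spencer class.

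Let $b=(b_{ijk})_{i<j<k}$ be a \v{C}ech $2$-cocycle with values in $\cO_\fX$, and let $\beta\in H^2(X,\cO_X)$ be the class of its reduction. Put $\alpha_{ijk}=\exp(tb_{ijk})$. We call $(\fX,\alpha)$ a {\em twisted deformation of type $(\kappa,\beta)$}.

A {\em twisted sheaf} is a family of coherent sheaves $\cF_i$ on $\fX|_{U_i}$, together with isomorphisms $g_{ij}:\cF_j\to\cF_i$ over $U_{ij}$ for $i<j$, such that $g_{ij}g_{jk}=\alpha_{ijk}g_{ik}$. Twisted sheaves form an abelian category. Those killed by $t$ are the coherent sheaves on $X$.

\begin{lemma}\label{lem:exist}
Twisted deformations of every type $(\kappa,\beta)$ exist.
\end{lemma}
\begin{proof}
By the Bogomolov--Tian--Todorov theorem (see \cite{Kawamata}), the deformations of $X$ are unobstructed. This gives $\fX$ with Kodaira--Spencer class $\kappa$. By \cite[Th\'eor\`eme~5.5]{Deligne}, Hodge cohomology commutes with base change for smooth proper morphisms in characteristic zero. So the maps $H^2(\cO_\fX/t^{k+1})\to H^2(\cO_\fX/t^k)$ are onto. Cochains on an affine cover lift as well. Hence a cocycle representing $\beta$ lifts, order by order, to a cocycle $b$.
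\end{proof}

\subsection{Maurer--Cartan elements}
Let $K$ be a field. We call a $K[[t]]$-module {\em topologically free} if it is $t$-torsion-free and $t$-adically complete. For a bounded complex $C$ of such modules there are exact sequences
\begin{equation}\label{eq:bockstein}
0\to H^q(C)/t\to H^q(C/t)\to H^{q+1}(C)[t]\to0.
\end{equation}
If $H^*(C/t)$ is finite-dimensional, then $H^*(C)$ is finitely generated over $K[[t]]$. Indeed, the homological perturbation lemma gives a homotopy equivalence between $C$ and a complex with terms $H^q(C/t)[[t]]$.

\begin{lemma}\label{lem:MC}
Let $(\cC,\delta)$ be a dg $K[[t]]$-algebra with topologically free terms. Let $a_0\in\cC^1/t$ satisfy $\delta a_0+a_0^2=0$, and put $D_0=\delta+[a_0,-]$. If $H^2(\cC/t,D_0)=0$, then $a_0$ lifts to an element $a\in\cC^1$ with $\delta a+a^2=0$.
\end{lemma}
\begin{proof}
Suppose that $a$ lifts $a_0$ and $\delta a+a^2=t^ke$ with $k\geq1$. The identity $\delta e+[a,e]=0$ shows that $e$ is a $D_0$-cocycle modulo $t$. So $e\equiv D_0c$ for some $c\in\cC^1$, and $a-t^kc$ solves the equation modulo $t^{k+1}$. These approximations converge.
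\end{proof}

\subsection{Twisted complexes}\label{sub:complexes}
We use the twisting cochains of Toledo and Tong \cite{TT}, modified by $\alpha$. Let $(G,d)$ be a bounded complex of vector bundles on $X$, and put $P_i^q=G^q(U_i)[[t]]$, a finite projective $R_i$-module. Define
$$\cC^{p,q}=\prod_{I=(i_0<\cdots<i_p)}\Hom^q_{R_I}(P_{i_p}\otimes R_I,\,P_{i_0}\otimes R_I),$$
in total degree $p+q$. For $f\in\cC^{p,q}$ and $f'\in\cC^{r,s}$, set
\begin{align*}
(ff')_{i_0\ldots i_{p+r}}&=(-1)^{qr}f_{i_0\ldots i_p}\circ f'_{i_p\ldots i_{p+r}},\\
(\delta f)_{i_0\ldots i_{p+1}}&=\sum_{k=1}^{p}(-1)^k\alpha_{i_{k-1}i_ki_{k+1}}f_{i_0\ldots\widehat{i_k}\ldots i_{p+1}}.
\end{align*}
The cocycle condition on $\alpha$ gives $\delta^2=0$, and the Leibniz rule follows by separating the terms with $k\leq p$ from the others. So $\cC$ is a bounded dg algebra with topologically free terms.

Let $a_0\in\cC^1/t$ have the components $d$ in bidegree $(0,1)$ and $\id_G$ in bidegree $(1,0)$. Then $\delta a_0+a_0^2=0$. The commutator with $a_0$ supplies the two outer faces missing from $\delta$, as well as the internal differential. Thus $(\cC/t,D_0)$ is the total \v{C}ech complex of $\cH om^\bullet(G,G)$, and
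\begin{equation}\label{eq:ext}
H^*(\cC/t,D_0)=\Ext^*(G,G).
\end{equation}

Suppose that $a=(d_i,g_{ij},h_{ijk},\ldots)$ lifts $a_0$ and satisfies $\delta a+a^2=0$. In \v{C}ech degrees $0$, $1$ and $2$ this equation reads
$$d_i^2=0,\qquad g_{ij}d_j=d_ig_{ij},\qquad g_{ij}g_{jk}-\alpha_{ijk}g_{ik}=-d_ih_{ijk}-h_{ijk}d_k.$$
The $g_{ij}$ reduce to the identity, so they are isomorphisms of complexes. Hence the cohomology sheaves of the complexes $(P_i,d_i)$ form twisted sheaves $\cH^q$. Let $\cT^q\subset\cH^q$ be the $t$-power torsion subsheaf. It is killed by a single power of $t$, by coherence. Put
$$\cF^q=\cH^q/\cT^q,\qquad F^q=\cF^q/t.$$

\begin{lemma}\label{lem:class}
We have $[G]=\sum_q(-1)^q[F^q]$ in $K_0(X)$.
\end{lemma}
\begin{proof}
The sequences \eqref{eq:bockstein} for the complexes $P_i$ glue, because $g_{ij}\equiv\id$ modulo $t$. Since $\cF^q$ is $t$-torsion-free, we obtain exact sequences of sheaves on $X$
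$$0\to\cH^q/t\to\cH^q(G)\to\cT^{q+1}[t]\to0,\qquad 0\to\cT^q/t\to\cH^q/t\to F^q\to0.$$
It remains to see that $\cT^q/t$ and $\cT^q[t]$ have the same class. By the snake lemma, the difference of these classes is additive on twisted sheaves killed by a power of $t$. It vanishes on those killed by $t$, hence on all of them.
\end{proof}

\section{Very general deformations}\label{sec:general}
We now determine which sheaves survive a twisted deformation. The first lemma is a case of the well-known description of first-order obstructions by the Atiyah class; see \cite{Toda}. We include a proof in the present notation. The symbol $\ctr$ denotes cup product followed by contraction.

\begin{lemma}\label{lem:atiyah}
There are constants $c_p\neq0$, depending only on $p$, with the following property. Let $\cF$ be a $t$-torsion-free twisted sheaf on a twisted deformation of type $(\kappa,\beta)$, and let $F=\cF/t$. Then, for all $p\geq0$,
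\begin{equation}\label{eq:ch}
\kappa\ctr\ch_{p+1}(F)=c_p\,\beta\cup\ch_p(F)\quad\text{in }H^{p+2}(X,\Omega^p_X).
\end{equation}
\end{lemma}
\begin{proof}
Choose a finite locally free resolution $\varepsilon:G\to F$, and form the algebra $\cC$ of \S\ref{sub:complexes} for $G$. We work modulo $t^2$. For any lift $a$ of $a_0$, write $\delta a+a^2=te$. Then $e$ is a $D_0$-cocycle whose class $o\in\Ext^2(F,F)$ does not depend on $a$. We compute $o$ in two ways.

First, choose connections $\nabla_i$ on the terms of $G|_{U_i}$. Take $d_i=d\otimes1$, and let $g_{ij}$ send a local section $x$ of $G$ to $x+t\,\kappa_{ij}\ctr\nabla_jx$. This map is $\cO_\fX$-linear because $s_j-s_i=t\kappa_{ij}$. For $a=(d_i,g_{ij})$, the only non-zero components of $e$ are
$$e_{ij}=\kappa_{ij}\ctr[\nabla_j,d],\qquad e_{ijk}=\kappa_{ij}\ctr(\nabla_j-\nabla_k)-b_{ijk}.$$
The cocycle $([\nabla_j,d],\,\nabla_j-\nabla_k)$ represents the Atiyah class $\At\in\Ext^1(F,F\otimes\Omega_X^1)$, with a suitable sign convention. Hence $o=\kappa\ctr\At-\beta\cdot\id_F$.

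Second, $\cF_i/t^2$ is flat over $\bbC[t]/t^2$. So $d$ and $\varepsilon$ lift to a resolution $(P_i,d_i)$ of $\cF_i/t^2$. The gluing maps of $\cF$ lift to chain maps $g_{ij}$. Their reductions are homotopic to the identity, and after a change by lifted homotopies they are equal to it. For this choice of $a=(d_i,g_{ij})$, the only components of $e$ are the $e_{ijk}$, where
$$te_{ijk}=g_{ij}g_{jk}-\alpha_{ijk}g_{ik}.$$
The right-hand side induces zero on $\cF/t^2$. Since $t:F\to\cF/t^2$ is injective, $\varepsilon\circ e_{ijk}=0$. Composition with $\varepsilon$ is a quasi-isomorphism $\cH om^\bullet(G,G)\to\cH om^\bullet(G,F)$, and so $o=0$.

We have shown that $\kappa\ctr\At=\beta\cdot\id_F$. Contraction is a derivation and the trace is cyclic (cf.\ \cite[\S4]{BF}), so
$$\kappa\ctr\tr(\At^{p+1})=(p+1)\tr\big((\kappa\ctr\At)\At^p\big)=(p+1)\,\beta\cup\tr(\At^p).$$
Finally, $\tr(\At^p)$ is a universal non-zero multiple of $\ch_p(F)$.
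\end{proof}

\begin{proposition}\label{prop:general}
Let $X$ be symplectic. There is a twisted deformation of $X$ on which every $t$-torsion-free twisted sheaf $\cF$ has a reduction $\cF/t$ of finite length.
\end{proposition}
\begin{proof}
Let $\sigma$ be the symplectic form, $\bar\sigma\in H^2(X,\cO_X)$ its conjugate, and $\omega\in H^1(X,\Omega_X^1)$ an ample class. Since $\sigma$ identifies $T_X$ with $\Omega^1_X$, there is a class $\kappa\in H^1(X,T_X)$ with $\kappa\ctr\sigma=\omega$.

Consider the triples $(p,u,u')$ in which $u$ and $u'$ are rational classes of types $(p,p)$ and $(p+1,p+1)$, and $\bar\sigma\cup u\neq0$. There are countably many of them. For each, the equation
$$\kappa\ctr u'=c_p\,\lambda\,\bar\sigma\cup u$$
has at most one solution $\lambda\in\bbC$. Fix $\lambda$ solving none of these equations. By Lemma~\ref{lem:exist} there is a twisted deformation of type $(\kappa,\lambda\bar\sigma)$.

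Let $\cF$ be a $t$-torsion-free twisted sheaf on it. Suppose that $F=\cF/t$ is non-zero, with support of codimension $p$. By Grothendieck--Riemann--Roch, $\ch_i(F)=0$ for $i<p$, and $z=\ch_p(F)$ is the class of a non-zero effective cycle.

Equation \eqref{eq:ch} for the index $p-1$ gives $\kappa\ctr z=0$; for $p=0$ this holds trivially. Equation \eqref{eq:ch} for the index $p$, together with the choice of $\lambda$, gives $\bar\sigma\cup z=0$. Since $z$ is real, $\sigma\cup z=0$ as well. Therefore
$$0=\kappa\ctr(\sigma\cup z)=\omega\cup z+\sigma\cup(\kappa\ctr z)=\omega\cup z.$$
An ample class has positive degree on a non-zero effective cycle of positive dimension. So the support of $F$ is finite.
\end{proof}

For part (ii) of Theorem~\ref{thm:main} we need a local statement, obtained from a second, non-commutative, deformation.

\begin{lemma}\label{lem:weyl}
Let $K$ be a field of characteristic zero and $R$ a commutative $K$-algebra. Assume that $R$ has commuting $K$-derivations $\partial_1,\partial_2$ and elements $z_1,z_2$ with $\partial_iz_j=\delta_{ij}$. Let $P$ be a bounded complex of finite free $R$-modules whose cohomology is finite-dimensional over $K$. If $\Ext^{-1}_R(P,P)=\Ext^2_R(P,P)=0$, then $P$ is acyclic.
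\end{lemma}
\begin{proof}
Let $B$ be $R[[s]]$ with the associative product
$$f\star f'=\sum_{k\geq0}\frac{s^k}{k!}\,\partial_1^kf\cdot\partial_2^kf'.$$
Then $z_1\star z_2-z_2\star z_1=s$. Lift the terms of $P$ to free left $B$-modules. Apply Lemma~\ref{lem:MC} to their graded endomorphism algebra, with $\delta=0$. It lifts the differential of $P$, and so gives a complex $Q$ of $B$-modules with $Q/s=P$.

Each $H^q(Q)$ is finitely generated over $K[[s]]$. Thus $H^q(Q)[1/s]$ is a finite-dimensional $K((s))$-vector space with two operators whose commutator is the scalar $s$. Taking traces shows that it is zero.

So $Q[1/s]$ is a bounded acyclic complex of free modules, hence contractible. Consequently the class of $\id_Q$ in $H^0(\End^\bullet_BQ)$ is killed by a power of $s$. By \eqref{eq:bockstein} and the vanishing of $\Ext_R^{-1}(P,P)$, this group has no $s$-torsion. Hence $\id_Q$ is null-homotopic, and so is $\id_P$.
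\end{proof}

\section{Proof of Theorem~\ref{thm:main}}
\begin{proof}
Represent $E$ by a bounded complex $G$ of vector bundles. Choose the cover so that each $U_i$ has \'etale coordinates and the terms of $G$ are free on it. Take the twisted deformation of Proposition~\ref{prop:general}, and form the algebra $\cC$ for $G$. By \eqref{eq:ext} and Lemma~\ref{lem:MC}, the element $a_0$ lifts to a solution $a$ of $\delta a+a^2=0$. We obtain twisted sheaves $\cF^q$ as in \S\ref{sub:complexes}.

By Proposition~\ref{prop:general} the sheaves $F^q$ have finite length. By Lemma~\ref{lem:class}, $[E]$ is then a combination of classes $[\cO_x]$. Since $\chi(\cO_x,\cO_y)=0$ for all points $x$ and $y$, this proves (i).

Assume now that $\Ext^{-1}(E,E)=0$ too. Let $H^q$ be the cohomology of $\cC$ for the differential $\delta+[a,-]$. These are finitely generated $\bbC[[t]]$-modules. From \eqref{eq:bockstein}, \eqref{eq:ext} and Nakayama's lemma we get
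\begin{equation}\label{eq:vanish}
H^{-1}=H^2=0,\qquad H^0[t]=0.
\end{equation}

Let $\Sigma$ be the union of the supports of the $F^q$, a finite set. By Nakayama's lemma the $\cF^q$ are supported on $\Sigma$. Each $\cF^q_i(U_i)$ is complete with finite-dimensional reduction, so it is finitely generated over $\bbC[[t]]$. Therefore $P_i[1/t]$ has finite-dimensional cohomology over $K=\bbC((t))$.

Next we compare $H^q$ with local extension groups. Conjugation by the $g_{ij}$ glues the modules $H^q(\End^\bullet_{R_i}P_i)$ to an untwisted coherent sheaf $\cE^q$ on $\fX$, because the $\alpha_{ijk}$ are central. Filter $\cC$ by \v{C}ech degree, and identify $P_{i_p}$ with $P_{i_0}$ over $U_I$ by means of $g_{i_0i_1}\cdots g_{i_{p-1}i_p}$. This identification absorbs the factors $\alpha$ in $\delta$. So the first page of the resulting spectral sequence consists of the \v{C}ech complexes of the $\cE^q$, and the spectral sequence converges to $H^*$.

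On an affine open subset of $U_i\setminus\Sigma$, the complex $P_i$ becomes contractible after inverting $t$. Hence the quotient $\bar\cE^q$ of $\cE^q$ by its $t$-power torsion is supported on $\Sigma$, and has no higher \v{C}ech cohomology. The spectral sequence therefore degenerates after inverting $t$, and
\begin{equation}\label{eq:local}
H^q[1/t]\simeq\bigoplus_{x\in\Sigma}\bar\cE^q_x[1/t].
\end{equation}
The part of this sum indexed by $\Sigma\cap U_i$ is $\Ext^q_{R_i[1/t]}(P_i[1/t],P_i[1/t])$. By \eqref{eq:vanish} this group vanishes for $q=-1$ and $q=2$.

Since $\dim X\geq2$, two of the \'etale coordinates on $U_i$ and their partial derivatives show that $R_i[1/t]=\cO_X(U_i)((t))$ satisfies the assumptions of Lemma~\ref{lem:weyl}. So every $P_i[1/t]$ is acyclic, and \eqref{eq:local} gives $H^0[1/t]=0$. As $H^0$ has no torsion, $H^0=0$. But the unit of $\cC$ defines a class in $H^0$ which reduces to $\id_E$. Hence $E=0$, which proves (ii).
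\end{proof}

\section{Remaining proofs}\label{sec:proofs}
\subsection*{Theorem~\ref{thm:spherical}}
A spherical object on a variety of dimension $2n>2$ has $\Ext^2(E,E)=0$ and $\chi(E,E)=2$. This contradicts Theorem~\ref{thm:main}(i).

\subsection*{Theorem~\ref{thm:heart}}
Objects of a heart have no negative self-extensions, so Theorem~\ref{thm:main}(ii) applies.

\subsection*{Theorem~\ref{thm:sp}}
We first collect spherical objects on $X$. Line bundles are spherical.

The scheme $L\subset\Gr(2,10)$ of lines on $\Gr$ is the flag variety $\mathrm{Fl}(1,3;5)$. It has dimension $8$, half that of $\Gr(2,10)$. The Schubert classes of this dimension are orthonormal, so $[L]^2>0$. By Kleiman's transversality theorem, the scheme $L\cap gL$ of lines on $X$ is finite, reduced and non-empty. So $X$ contains a line $\ell$ whose normal bundle has no sections. This bundle has degree $-2$, hence equals $\cO(-1)^{\oplus2}$. It follows that all the sheaves $\cO_\ell(k)$ are spherical; see \cite[\S8.1]{Huybrechts}.

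Let $\cU$ be the tautological subbundle on $\Gr$. The Pfaffian resolution of $\cO_{g\Gr}$ restricts to an exact sequence on $\Gr$:
\begin{equation}\label{eq:pfaff}
0\to\cO(-5)\to\cO(-3)^{\oplus5}\to\cO(-2)^{\oplus5}\to\cO\to\cO_X\to0.
\end{equation}
By \cite{Kuznetsov}, the sequence $\cO,\cU^\vee,\cO(1),\cU^\vee(1),\ldots,\cO(4),\cU^\vee(4)$ is exceptional on $\Gr$. Thus $\cO(-k)$, $\cU^\vee(-k)$ and $\cE nd(\cU)(-k)$ are acyclic for $1\leq k\leq4$. Serre duality on $\Gr$ shows that $\cU^\vee(-5)$ is acyclic too, and that $\cE nd(\cU)(-5)$ has cohomology $\bbC[-6]$.

Tensoring \eqref{eq:pfaff} with $\cE nd(\cU)$, $\cO(1)$ and $\cU^\vee$, we find that $\cU^\vee|_X$ is spherical, that $\chi(X,\cO(1))=10$, and that $\chi(X,\cU^\vee)=5$. Since $\cU^\vee(-1)\simeq\cU$, Serre duality on $X$ gives $\chi(X,\cU^\vee(-1))=-5$.

Choose a point $o\in X$ and put
\begin{equation}\label{eq:basis}
x_1=[\cO_X],\quad y_1=[\cO_o],\quad x_2=[\cO_X(1)]-x_1-10y_1,\quad y_2=-[\cO_\ell(-1)].
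\end{equation}
Then $\chi(x_i,y_j)=\delta_{ij}$ and $\chi(x_1,x_2)=\chi(y_1,y_2)=0$. These four classes span a unimodular sublattice of full rank, so they form a symplectic basis of $\Knum(X)$. Pairing with this basis gives the classes of the spherical objects $\cO_X$, $\cO_X(1)$, $\cO_\ell(k-1)$ and $\cU^\vee|_X$. They are, respectively,
$$x_1,\qquad x_1+x_2+10y_1,\qquad ky_1-y_2,\qquad 2x_1+x_2+5y_1+10y_2.$$

The twist by a spherical object of class $v$ acts by $T_v(w)=w-\chi(v,w)v$. Let $\Gamma$ be the group generated by these transvections, and let $\Delta=\{v\mid T_v\in\Gamma\}$. The set $\Delta$ is stable under $\Gamma$ and under change of sign. It contains $x_1$, $y_2$ and $y_1-y_2$.

Write a vector as $(\xi,\eta)\in\bbZ^2\oplus\bbZ^2$, where $\xi$ consists of its $x$-coordinates and $\eta$ of its $y$-coordinates. Then $T_{ky_1-y_2}$ is the map $(\xi,\eta)\mapsto(\xi,\eta+S\xi)$ with $S=\left(\begin{smallmatrix}k^2&-k\\-k&1\end{smallmatrix}\right)$. Hence $\Gamma$ contains this map for every integral symmetric matrix $S$ with $S_{11}\equiv S_{12}\pmod 2$. We now proceed in three steps.
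\begin{itemize}
\item[(a)] Apply $S=\mathrm{diag}(-10,0)$ to $[\cO_X(1)]$. This gives $x_1+x_2\in\Delta$.
\item[(b)] Apply $S=\mathrm{diag}(-2,-10)$ to $[\cU^\vee|_X]$, to get $2x_1+x_2+y_1$. Then $T_{x_1}^2$ gives $x_2+y_1$, and $S=\left(\begin{smallmatrix}-1&-1\\-1&0\end{smallmatrix}\right)$ gives $x_2\in\Delta$.
\item[(c)] The maps $T_{x_2}$ and $T_{y_2}$ generate $\mathrm{SL}_2(\bbZ)$ on the span of $x_2,y_2$, and they fix $x_1$. So (a) implies $x_1-y_2\in\Delta$. Finally, $T_{x_1-y_2}(y_1-y_2)=y_1-x_1$ and $T_{x_1}^{-1}(y_1-x_1)=y_1$, whence $y_1\in\Delta$.
\end{itemize}
Thus $\Delta$ contains $y_1$, $x_1$, $y_1-y_2$, $x_2$ and $y_2$. The corresponding transvections are the images of the five standard Dehn twists in genus two, and they generate $\Sp_4(\bbZ)$; see \cite[Chapters~4 and~6]{FM}.

\subsection*{Theorem~\ref{thm:LO}}
The basis \eqref{eq:basis} is defined on both $X$ and $Y$. Let $\iota:\Knum(X)\to\Knum(Y)$ be the isometry matching the two bases. Any equivalence $\Db(X)\to\Db(Y)$ induces an isometry of these lattices. By Theorem~\ref{thm:sp}, we can compose it with spherical twists and their inverses to obtain an equivalence $\Phi$ inducing $\iota$. Write $\Phi^H$ for its action on rational cohomology.

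The even cohomology rings of $X$ and $Y$ are generated by the hyperplane classes. Let $\rho$ be the ring isomorphism between them which matches these classes. Both threefolds have degree $25$, so $\rho$ preserves the classes of a line and of a point. It also preserves the Todd class, since $\chi(\cO(1))=10$ determines $c_2$. Therefore $\rho$ and $\Phi^H$ agree on the Mukai vectors of the basis \eqref{eq:basis}, and hence on all of the even cohomology.

The odd cohomology is concentrated in degree three, and $\Phi^H$ preserves parity. So $\Phi^H$ is graded. It preserves the Mukai pairing and the point class, so it respects the product $H^3\times H^3\to H^6$. Since $H^5=0$, it is a ring isomorphism. It preserves the sums $\bigoplus_{q-p=k}H^{p,q}$ (see \cite[\S5.2]{Huybrechts}), and being graded it preserves each $H^{p,q}$. The rational numerical Chow ring is the even cohomology ring, so its codimension filtration is preserved.

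It remains to treat the HKR filtrations. We use the HKR isomorphisms modified by $\sqrt{\td}$. The modification does not change the filtrations, since it can only raise the degree of a form and lower that of a polyvector field. By \cite{MS}, these isomorphisms identify the action of $\Phi$ on Hochschild homology with $\Phi^H$. So the filtration on Hochschild homology is preserved.

By \cite{CRV}, they also identify the action of Hochschild cohomology on Hochschild homology with contraction. Contraction with a non-zero holomorphic $3$-form gives isomorphisms
$$H^q(X,\textstyle\bigwedge^pT_X)\simeq H^q(X,\Omega_X^{3-p}),$$
and likewise on $Y$. The map $\Phi^H$ preserves both $H^{3,0}$ and the Hodge bigrading. Hence the induced map on Hochschild cohomology preserves each summand $H^q(\bigwedge^pT)$. This shows that $\Phi$ is strongly filtered.

\begin{thebibliography}{99}

\bibitem{Beckmann} T.~Beckmann, {\em Atomic objects on hyper-K\"ahler manifolds}. arXiv:2202.01184.

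\bibitem{BCP} L.~Borisov, A.~C\u{a}ld\u{a}raru and A.~Perry, {\em Intersections of two Grassmannians in $\bbP^9$}. J. Reine Angew. Math. {\bf 760} (2020).

\bibitem{BF} R.-O.~Buchweitz and H.~Flenner, {\em A semiregularity map for modules and applications to deformations}. Compositio Math. {\bf 137} (2003).

\bibitem{CRV} D.~Calaque, C.~Rossi and M.~Van den Bergh, {\em C\u{a}ld\u{a}raru's conjecture and Tsygan's formality}. Ann. of Math. {\bf 176} (2012).

\bibitem{CL} F.~Caucci and L.~Lombardi, {\em Irregular fibrations of derived equivalent varieties}. arXiv:2207.14081.

\bibitem{Deligne} P.~Deligne, {\em Th\'eor\`eme de Lefschetz et crit\`eres de d\'eg\'en\'erescence de suites spectrales}. Publ. Math. IH\'ES {\bf 35} (1968).

\bibitem{FM} B.~Farb and D.~Margalit, {\em A primer on mapping class groups}. Princeton University Press, 2012.

\bibitem{GKLR} M.~Green, Y.-J.~Kim, R.~Laza and C.~Robles, {\em The LLV decomposition of hyper-K\"ahler cohomology}. arXiv:1906.03432.

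\bibitem{Huybrechts} D.~Huybrechts, {\em Fourier--Mukai transforms in algebraic geometry}. Oxford University Press, 2006.

\bibitem{HMS1} D.~Huybrechts, E.~Macr\`i and P.~Stellari, {\em Stability conditions for generic K3 categories}. Compositio Math. {\bf 144} (2008).

\bibitem{HMS2} D.~Huybrechts, E.~Macr\`i and P.~Stellari, {\em Derived equivalences of K3 surfaces and orientation}. Duke Math. J. {\bf 149} (2009).

\bibitem{HT} D.~Huybrechts and R.~Thomas, {\em $\bbP$-objects and autoequivalences of derived categories}. Math. Res. Lett. {\bf 13} (2006).

\bibitem{Janssen} W.~Janssen, {\em Skew-symmetric vanishing lattices and their monodromy groups}. Math. Ann. {\bf 266} (1983).

\bibitem{Kawamata} Y.~Kawamata, {\em Unobstructed deformations: a remark on a paper of Z.~Ran}. J. Algebraic Geom. {\bf 1} (1992).

\bibitem{Kuznetsov} A.~Kuznetsov, {\em Exceptional collections for Grassmannians of isotropic lines}. Proc. London Math. Soc. {\bf 97} (2008).

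\bibitem{KP} A.~Kuznetsov and A.~Perry, {\em Categorical joins}. J. Amer. Math. Soc. {\bf 34} (2021).

\bibitem{LO1} M.~Lieblich and M.~Olsson, {\em Fourier--Mukai partners of K3 surfaces in positive characteristic}. Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 48} (2015).

\bibitem{LO} M.~Lieblich and M.~Olsson, {\em Derived categories and birationality}. arXiv:2001.05995.

\bibitem{Lowen} W.~Lowen, {\em Obstruction theory for objects in abelian and derived categories}. Comm. Algebra {\bf 33} (2005).

\bibitem{MS} E.~Macr\`i and P.~Stellari, {\em Infinitesimal derived Torelli theorem for K3 surfaces}, with an appendix by S.~Mehrotra. Int. Math. Res. Not. (2009).

\bibitem{OR} J.~C.~Ottem and J.~V.~Rennemo, {\em A counterexample to the birational Torelli problem for Calabi--Yau threefolds}. J. London Math. Soc. {\bf 97} (2018).

\bibitem{ST} P.~Seidel and R.~Thomas, {\em Braid group actions on derived categories of coherent sheaves}. Duke Math. J. {\bf 108} (2001).

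\bibitem{Toda} Y.~Toda, {\em Deformations and Fourier--Mukai transforms}. J. Differential Geom. {\bf 81} (2009).

\bibitem{TT} D.~Toledo and Y.~L.~Tong, {\em Duality and intersection theory in complex manifolds I}. Math. Ann. {\bf 237} (1978).

\bibitem{Verbitsky} M.~Verbitsky, {\em Tri-analytic subvarieties of hyperkaehler manifolds}. Geom. Funct. Anal. {\bf 5} (1995).

\end{thebibliography}

\end{document}
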